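\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On the number of bits needed to decide whether a product of two permutations is a cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\E}{\operatorname{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\CYC}{\mathrm{CYC}}
\newcommand{\CON}{\mathrm{CON}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\maketitle
{\center\small Mathematics Subject Classifications: 68Q11, 68Q17, 05A05, 05C40, 60C05\par}
{\center\small Keywords: random permutations, cycles, Fourier transform, graph connectivity, communication complexity\par}

\begin{abstract}
Two players, each holding a permutation of $[n]$, want to know whether the product is a single cycle. We prove that a randomized protocol with bounded error must exchange $\Omega(n\ln\ln n)$ bits, regardless of the number of rounds. It follows that the randomized communication complexity of connectivity of $n$-vertex graphs is not $O(n)$. The proof concerns the product of two independent, non-uniform random permutations. Using the Fourier transform at the tensor powers of the permutation representation, we show that, under a spread condition on the factors, the counts of short cycles are asymptotically mixed Poisson, with means determined by the traces of the powers of one matrix. We then show that, on average, these traces cannot be much smaller than for the uniform permutation.
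\end{abstract}

\section{Introduction and main results}

In this paper we study the cycles of a product of two independent random permutations, and apply the results to a question about graph connectivity. Alice and Bob each hold a set of edges on the same $n$ vertices. They must decide whether the union is connected; call this problem $\CON_n$. They share a random string, may exchange any number of messages, and must be right with probability at least $2/3$ on every input. Let $R(\CON_n)$ be the least number of bits that suffices for all inputs and all random strings. Since Alice can send a spanning forest of her graph, $R(\CON_n)=O(n\ln n)$.

A.~Hajnal, W.~Maass and G.~Tur\'an \cite{HMT} proved that deterministic protocols do need $\Omega(n\ln n)$ bits. X.~Sun and D.~Woodruff \cite{SW} proved the same for randomized protocols consisting of one message. For general randomized protocols the best lower bound known to us is $\Omega(n)$, going back to L.~Babai, P.~Frankl and J.~Simon \cite{BFS}. Whether a linear number of bits is enough is a long-standing question; see, for instance, the discussion in \cite{Apers}.

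The closest earlier work is by R.~Raz and B.~Spieker \cite{RS}. They considered the problem $\CYC_n$, in which the players hold permutations $\alpha,\beta$ of $[n]$ and must decide whether $\gamma=\beta\alpha$ is an $n$-cycle. Equivalently, they must decide whether the union of two perfect matchings between two $n$-sets is connected. Raz and Spieker showed that the matrix of this problem has rank only $2^{O(n)}$, and yet its nondeterministic complexity is $\Omega(n\ln\ln n)$. Their bound concerns rectangles ${\cal A}\times{\cal B}$ of inputs in which \emph{every} product is an $n$-cycle, so it does not apply to protocols that may err. Our main result is
\begin{equation}\label{main}
R(\CYC_n)=\Omega(n\ln\ln n),\qquad R(\CON_n)=\Omega(n\ln\ln n).
\end{equation}
Thus a linear number of bits is not enough. We do not determine the exact order of $R(\CON_n)$, which remains between $n\ln\ln n$ and $n\ln n$.

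A similar product appears in the treatment of random surfaces by S.~Chmutov and B.~Pittel \cite{CP}, which builds on the work of A.~Gamburd \cite{Gamburd}. They encode a surface by a product of two independent random permutations. Then they use multiplicativity of the Fourier transform to show that the product forgets how its factors were chosen, parity aside. A short protocol that accepts a rectangle also leaves us with two independent random permutations, uniform on ${\cal A}$ and on ${\cal B}$. If their product forgets enough, then the rectangle must contain many inputs that should have been rejected.

In \cite{CP} the factors are uniform on conjugacy classes, so their Fourier transforms are scalar matrices, controlled by the character bound of M.~Larsen and A.~Shalev \cite{LS}. Here ${\cal A}$ and ${\cal B}$ are arbitrary sets, of density less than $e^{-n}$, and the product need not be close to uniform. For example, split $[n]$ into $p$ equal blocks, let $\alpha$ preserve each block, and let $\beta$ shift the blocks cyclically. This rectangle has density at least $p^{-2n}$, and all cycle lengths of $\gamma$ are divisible by $p$. However, for a fixed multiple $\ell$ of $p$ the expected number of $\ell$-cycles is about $p/\ell$. So, averaged over $\ell$, cycles are as frequent as in the uniform permutation. We prove that a one-sided form of this averaged statement survives in general.

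In Section \ref{s:poisson} we show, Theorem \ref{poisson}, that for ``spread'' factors the numbers of short cycles have the moments of a mixture of independent Poisson variables with means $\tr(W^\ell)/\ell$. The matrix $W$ is nearly doubly stochastic and has small entries. In place of a character bound we use an entropy argument, the pinning method of A.~Montanari \cite{Montanari} and of P.~Raghavendra and N.~Tan \cite{RT}.

In Section \ref{s:moderate} we bound an average of these traces from below. We deduce, Theorem \ref{compare}, that having just one cycle of moderate length is not much less likely than having none.

In Section \ref{s:rect} we remove the spread condition, Theorem \ref{rect}. We adapt the density-restoring partition of M.~G\"o\"os, T.~Pitassi and T.~Watson \cite{GPW}, letting each player contract the arcs revealed by the other.

In the last Section \ref{s:bits} we prove \eqref{main}, Theorem \ref{bits} and Corollary \ref{graphs}, by the corruption method of A.~Yao \cite{Yao} and A.~Razborov \cite{Razborov}.

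\section{Limiting Poisson law}\label{s:poisson}

Throughout, $n$ is sufficiently large, all constants in the estimates are absolute, and
\[
N=\lfloor(\ln n)^{1/6}\rfloor,\quad \tau=\frac1N,\quad L=N^2,\quad k=L(L+1),\quad
h=\Bigl\lfloor\frac{\tau n}{20}\Bigr\rfloor,\quad \eps=\frac hn .
\]
The letter $r$ denotes a number in $[1,N^{1/4}]$, and $(m)_s=m(m-1)\cdots(m-s+1)$.

We identify a bijection $\alpha$ with its set of arcs $(u,\alpha(u))$. A random bijection between two $m$-sets is \emph{$r$-spread} if
\begin{equation}\label{spread}
\Pr(\alpha\supseteq T)\le \frac{r^{|T|}}{(m)_{|T|}}
\end{equation}
for every partial bijection $T$. Since $(m)_s\ge (m!)^{s/m}\ge(m/e)^s$, this implies $\Pr(\alpha\supseteq T)\le(er/m)^{|T|}$.

It will be convenient to allow paths as well as cycles. A \emph{system} is a pair of bijections
\[
\alpha:U\to V,\qquad \beta:V^*\to U^*,
\]
where $U\cup U^*$ is disjoint from $V\cup V^*$. Their arcs form disjoint directed paths and cycles, in which $\alpha$-arcs and $\beta$-arcs alternate. The \emph{length} of a cycle is its number of $\alpha$-arcs. The \emph{sinks} are the elements of $U^*\setminus U$ and of $V\setminus V^*$. A random system on four fixed sets is \emph{admissible} if $\alpha$ and $\beta$ are independent and $r$-spread, both $|U|$ and $|V^*|$ lie in $[n/2,n]$, and there are at most $h$ sinks.

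\begin{Theorem}\label{poisson}
For every admissible random system there is a random square matrix $W$, of order $m\in[n/2,2n]$, with the following properties.

\noindent{\bf (i)} The entries of $W$ lie in $[0,32r/n]$, its row and column sums are at most $1$, and the sum of all its entries is at least $(1-3\eps)m$.

\noindent{\bf (ii)} If $\ell_1+\dots+\ell_j\le k$, then the expected number of ordered $j$-tuples of distinct cycles, of lengths $\ell_1,\dots,\ell_j$, equals
\[
\E\prod_{i=1}^j\frac{\tr W^{\ell_i}}{\ell_i}+O\bigl(n^{-1/6}\bigr).
\]
\end{Theorem}

\noindent{\bf Note.} For uniform permutations one may take all entries of $W$ equal to $1/n$, and (ii) gives the classical Poisson means $1/\ell$.\medskip

For $\mathbf u\in U^s$ and $\mathbf v\in V^s$, put
\[
\hat\alpha_s(\mathbf u,\mathbf v)=\Pr\bigl(\alpha(u_i)=v_i\text{ for all }i\le s\bigr).
\]
Once $U$ and $V$ are identified, the matrix $\hat\alpha_s$ is the Fourier transform of the law of $\alpha$ at the $s$-th tensor power of the permutation representation. We first show that it is close to a mixture of tensor powers.

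\begin{Lemma}\label{tensor}
Let $\alpha:U\to V$ be $r$-spread, with $|U|=m\in[n/2,n]$. There is a random $U\times V$ matrix $K$ with entries in $[0,16r/m]$, row and column sums at most $1$, and sum of entries at least $m-n^{3/4}$, such that for all $s\le k$
\begin{equation}\label{l1}
\sum_{\mathbf u\in U^s,\,\mathbf v\in V^s}
\Bigl|\hat\alpha_s(\mathbf u,\mathbf v)-\E\prod_{i=1}^sK(u_i,v_i)\Bigr|\le m^sn^{-1/5}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $i_1,i_2,\dots$ be uniform on $U$, independent of each other and of $\alpha$. The arcs $\xi_j=(i_j,\alpha(i_j))$ form an exchangeable sequence, and any $s$ of them have the joint law $m^{-s}\hat\alpha_s$. By exchangeability, the conditional Shannon entropies $\eta_t=\Ent(\xi_{t+1}\mid\xi_1,\dots,\xi_t)$ satisfy
\[
2\ln n\ge\eta_0\ge\eta_1\ge\dots\ge0 .
\]
So the sum of $\eta_t-\eta_{t+k}$ over all $t$ is at most $2k\ln n$, and we can fix $t\le\sqrt n$ with $\eta_t-\eta_{t+k}\le 2kn^{-1/2}\ln n$.

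Put $\Xi=(\xi_1,\dots,\xi_t)$ and $K_0(u,v)=\Pr(\alpha(u)=v\mid\Xi)$. The matrix $K_0$ is doubly stochastic. Given $\Xi$, each later arc has the law $K_0/m$. The expected relative entropy of the conditional law of $(\xi_{t+1},\dots,\xi_{t+k})$ with respect to $(K_0/m)^{\otimes k}$ is
\[
k\eta_t-\sum_{j=0}^{k-1}\eta_{t+j}\le k(\eta_t-\eta_{t+k})\le 2k^2n^{-1/2}\ln n .
\]
Apply Pinsker's inequality, average over $\Xi$, and pass to marginals. For all $s\le k$ we obtain
\begin{equation}\label{pinsker}
\bigl\|m^{-s}\hat\alpha_s-\E(K_0/m)^{\otimes s}\bigr\|_1\le 2kn^{-1/4}\sqrt{\ln n},
\end{equation}
where $\|\cdot\|_1$ is the sum of the absolute values of the entries.

It remains to remove the large entries of $K_0$. For a fixed set $F\subseteq U\times V$, by \eqref{spread},
\[
\E\, 2^{|\alpha\cap F|}=\sum_{T\subseteq F}\Pr(\alpha\supseteq T)\le\exp(er|F|/m).
\]
Now let $F=F(\Xi)$ be the set of positions where $K_0>16r/m$. Since $\Xi$ takes at most $n^{2t}$ values, summing over them gives
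\[
\E\Bigl[2^{|\alpha\cap F(\Xi)|}\exp\bigl(-er|F(\Xi)|/m\bigr)\Bigr]\le n^{2t}.
\]
Let $D=\E\bigl[|\alpha\cap F|\,\big|\,\Xi\bigr]$. This is the sum of the entries of $K_0$ over $F$, so $D\ge16r|F|/m$. By Jensen's inequality,
\[
(\ln2-e/16)\E D\le 2t\ln n,\qquad\text{whence}\qquad \E D\le4\sqrt n\,\ln n .
\]

If $D\le n^{3/4}$, define $K$ by replacing the entries of $K_0$ in $F$ with zeros. Then $\|(K_0/m)^{\otimes s}-(K/m)^{\otimes s}\|_1\le sD/m\le 2kn^{-1/4}$. Otherwise let all entries of $K$ be $1/m$; this happens with probability at most $4n^{-1/4}\ln n$. Together with \eqref{pinsker}, the total error is $O(kn^{-1/4}\ln n)$, which proves \eqref{l1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
Let $K$ and $K'$ be independent matrices given by Lemma \ref{tensor} for $\alpha$ and $\beta$. Pad them with zeros, so that their rows and columns are indexed by $U\cup U^*$ and $V\cup V^*$ as appropriate. Put $W=KK'$ and $m=|U\cup U^*|$.

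The bounds on the entries, and on the row and column sums, are inherited from $K$ and $K'$. Since $|U|=|V|$, the order $m$ equals $|V\cap V^*|$ plus the number of sinks. Let $x_v$ be the $v$-th column sum of $K$, and $y_v$ the $v$-th row sum of $K'$. The sum of the entries of $W$ is
\[
\sum_{v\in V\cap V^*}x_vy_v\ge\sum_{v\in V\cap V^*}(x_v+y_v-1)\ge m-h-2n^{3/4}\ge(1-3\eps)m .
\]
This proves (i).

For (ii), let $s=\sum_i\ell_i$, and fix a permutation $\pi$ of $[s]$ with cycle lengths $\ell_1,\dots,\ell_j$. Write $\pi\mathbf u=(u_{\pi(1)},\dots,u_{\pi(s)})$. Choosing a starting point on each cycle, and using the independence of $\alpha$ and $\beta$, we see that $\prod_i\ell_i$ times the required expectation equals
\begin{equation}\label{convolution}
\sum_{\mathbf u,\mathbf v}\hat\alpha_s(\mathbf u,\mathbf v)\,\hat\beta_s(\mathbf v,\pi\mathbf u).
\end{equation}
Here $\mathbf u\in(U\cap U^*)^s$ and $\mathbf v\in(V\cap V^*)^s$ each have distinct coordinates. We make three changes in this sum.

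First, replace $\hat\alpha_s$ by $\E K^{\otimes s}$. By \eqref{spread}, every factor $\hat\beta_s$ in the sum is at most $(2er/n)^s$. So, by \eqref{l1}, the error is at most $(2er)^sn^{-1/5}$.

Second, replace $\hat\beta_s$ by $\E (K')^{\otimes s}$. The entries of $\E K^{\otimes s}$ are at most $(32r/n)^s$, so the error is at most $(32r)^sn^{-1/5}$.

Third, allow repeated coordinates. This adds at most $s^2n^{2s-1}$ terms, each at most $(32r/n)^{2s}$.

Since $k\ln(32r)=o(\ln n)$, the three errors add up to $n^{-1/5+o(1)}$. The resulting sum is
\[
\E\sum_{\mathbf u}\prod_{i=1}^sW(u_i,u_{\pi(i)})=\E\prod_{i=1}^j\tr W^{\ell_i},
\]
and (ii) follows.
\end{proof}

\section{Number of cycles of moderate length}\label{s:moderate}

Give a cycle of length $\ell$ the weight $w(\ell)=\min(\tau\ell,1)$. If a system has at least one cycle, let $\omega$ be the product of the weights of its cycles. If it has none, let $\omega=0$.

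\begin{Theorem}\label{compare}
For every admissible random system,
\[
\E\omega\ge\tfrac12\Pr(\text{there are no cycles})-O(e^{-N}).
\]
\end{Theorem}

\noindent{\bf Note.} It is essential that the constant $1/2$ does not depend on $r$. We will have $\ln r$ of the order of the number of bits per vertex, so a loss of even a fixed power of $r$ would ruin the application.\medskip

The example in the introduction shows that a single trace $\tr W^\ell$ may vanish. The next lemma bounds an average.

\begin{Lemma}\label{trace}
Every matrix $W$ of order $m\le 2n$ with property {\rm (i)} of Theorem \ref{poisson} satisfies
\[
\sum_{\ell=1}^L\frac{w(\ell)}{\ell}\tr W^\ell\ge\frac12 .
\]
\end{Lemma}

\begin{proof}
Write $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm, and $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm. The row and column sums of $W$ are at most $1$, so $\|W\|\le1$, and the entries of every $W^\ell$, $\ell\ge1$, are at most $32r/n$. Hence
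\begin{equation}\label{HS}
0\le\tr W^\ell\le64r,\qquad \|W\|_{\rm HS}^2\le64r .
\end{equation}
Put $z=1-\tau$ and
\[
Q=\tau(I-zW)^{-1}=\tau\sum_{\ell\ge0}z^\ell W^\ell,
\]
so that $\|Q\|\le1$. If $f=Qg$, then $\tau g=\tau f+z(f-Wf)$. Take the inner product with $f$. Since $\langle f,f-Wf\rangle\ge0$ and $z\ge1/2$, we get
\begin{equation}\label{positive}
\langle g,Qg\rangle\ge\|Qg\|^2,\qquad \langle f,f-Wf\rangle\le2\tau\|g\|^2 .
\end{equation}
As $\|W\|\le1$, both $\|f-Wf\|^2$ and $\|f-W^{\top}f\|^2$ are at most $2\langle f,f-Wf\rangle$. Therefore $W^2f$ and $(W^2)^{\top}f$ are both within $4\sqrt\tau\,\|g\|$ of $f$, and
\[
\bigl\|\bigl(W^2-(W^2)^{\top}\bigr)Q\bigr\|\le8\sqrt\tau .
\]
By \eqref{HS} and $r\le N^{1/4}$, it follows that
\begin{equation}\label{transpose}
\bigl|\tr(W^2QW^2)-\tr\bigl((W^2)^{\top}QW^2\bigr)\bigr|\le8\sqrt\tau\,\|W\|_{\rm HS}^2=o(1).
\end{equation}

Apply the first inequality in \eqref{positive} to each column $g$ of $W^2$. With $\one$ the all-ones vector, this gives
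\begin{equation}\label{square}
\tr\bigl((W^2)^{\top}QW^2\bigr)\ge\|QW^2\|_{\rm HS}^2\ge\bigl(m^{-1}\one^{\top}QW^2\one\bigr)^2 .
\end{equation}
The entries of $\one^{\top}W^j$ are at most $1$. The vector $\one-W\one$ is nonnegative, with sum at most $3\eps m$. So $\one^{\top}W^j\one-\one^{\top}W^{j+1}\one\le3\eps m$, and by induction $\one^{\top}W^j\one\ge(1-3\eps j)m$. Using $\eps\le\tau/20$, we obtain
\[
m^{-1}\one^{\top}QW^2\one\ge1-3\eps\Bigl(2+\frac z\tau\Bigr)\ge0.85-o(1).
\]
Combining this with \eqref{transpose} and \eqref{square}, we have
\[
\tau\sum_{\ell\ge4}z^{\ell}\tr W^{\ell}=z^4\tr(W^2QW^2)\ge0.72-o(1).
\]
By \eqref{HS}, the terms with $\ell>L$ contribute at most $64rz^L\le64re^{-N}=o(1)$. Finally, $\tau\ell z^\ell\le w(\ell)$ for all $\ell$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Let $X$ be the number of cycles of length at most $L$, and let $Y$ be the sum of their weights. Longer cycles have weight $1$, so $\omega\ge Y\,1_{\{X=1\}}$. With $W$ from Theorem \ref{poisson}, put
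\[
\Lambda=\sum_{\ell\le L}\frac{\tr W^\ell}{\ell},\qquad
\Lambda'=\sum_{\ell\le L}\frac{w(\ell)\tr W^\ell}{\ell}.
\]
By Lemma \ref{trace} and \eqref{HS},
\[
\tfrac12\le\Lambda'\le\Lambda\le64r(1+\ln L)\le L/e^2 .
\]
Let $0\le j\le L$. Sum part (ii) of Theorem \ref{poisson} over all choices of lengths up to $L$; the total length is at most $(j+1)L\le k$. Since $L^{L+1}=n^{o(1)}$, we get
\[
\E(X)_j=\E\Lambda^j+O(n^{-1/7}),\qquad
\E\bigl[Y(X-1)_j\bigr]=\E\bigl[\Lambda'\Lambda^j\bigr]+O(n^{-1/7}).
\]
For an integer $x\ge0$, the Bonferroni inequalities give
\[
\Bigl|1_{\{x=0\}}-\sum_{j<L}(-1)^j\frac{(x)_j}{j!}\Bigr|\le\frac{(x)_L}{L!}.
\]
Use this with $x=X$. Use it also with $x=X-1$, multiplied by $Y$, noting that $Y=0$ when $X=0$. As $\Lambda^L/L!\le e^{-L}$, we obtain
\[
\Pr(X=0)=\E e^{-\Lambda}+O(e^{-L}),\qquad
\E\bigl[Y\,1_{\{X=1\}}\bigr]=\E\bigl[\Lambda'e^{-\Lambda}\bigr]+O(Le^{-L}).
\]
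Since $\Lambda'\ge1/2$, and a system without cycles has $X=0$, the theorem follows.
\end{proof}

\section{Large rectangles}\label{s:rect}

Fix disjoint $n$-sets $U_0,V_0$ and a set $H\subseteq U_0$ with $|H|=h$. From now on $\alpha:U_0\to V_0$ and $\beta:V_0\to U_0$ are independent uniformly random bijections. Call a cycle of $\gamma=\beta\alpha$ \emph{free} if it does not meet $H$. Let ${\cal E}$ be the event that there are no free cycles. Let $\omega$ be $0$ on ${\cal E}$, and the product of the weights of the free cycles otherwise. A \emph{rectangle} is an event of the form $\{\alpha\in{\cal A},\ \beta\in{\cal B}\}$.

\begin{Theorem}\label{rect}
Let $C=(\ln\ln n)/60$. Every rectangle ${\cal R}$ with $\Pr({\cal R})\ge e^{-Cn}$ satisfies
\[
\E[\omega\mid{\cal R}]\ge\tfrac12\Pr({\cal E}\mid{\cal R})-O(e^{-N}).
\]
\end{Theorem}

\noindent{\bf Note.} The order of $C$ cannot be increased. If $h$ divides $n$, take the example in the introduction with $p=n/h$ and with $H$ as one of the blocks. That rectangle lies inside ${\cal E}$, and its probability is at least $p^{-2n}=e^{-O(n\ln\ln n)}$.

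\begin{proof}
Put $r=4e^{2C+4}$. Then $r=O((\ln n)^{1/30})$, so $r\le N^{1/4}$.

We subdivide ${\cal R}$ by a sequence of moves, made by Alice and Bob in turn. At each stage we have a subrectangle ${\cal A}'\times{\cal B}'$, four sets $U,V,V^*,U^*$, and a system $(\alpha',\beta')$ on these sets. Here $\alpha'$ is a function of $\alpha\in{\cal A}'$, and $\beta'$ is a function of $\beta\in{\cal B}'$. Probabilities within a move refer to the uniform distribution on the current subrectangle, under which $\alpha'$ and $\beta'$ are independent.

At the start $\alpha'=\alpha$, and $\beta'$ is obtained from $\beta$ by replacing each value $u\in H$ with a new symbol $u^*$. This system has $h$ sinks, and its cycles are exactly the free cycles.

We describe a move by Alice; a move by Bob is symmetric. Let $m=|U|$.

\smallskip\noindent{\bf (a)} Alice sets aside those $\alpha\in{\cal A}'$ for which the preceding move destroyed a cycle, in the sense of (c) below. They form a terminal subrectangle. Let ${\cal A}_1$ be the rest of ${\cal A}'$.

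\smallskip\noindent{\bf (b)} For $i=1,2,\dots$, while ${\cal A}_i\ne\emptyset$, she chooses a partial bijection $T_i$, maximal under inclusion subject to
\begin{equation}\label{maximal}
\Pr(\alpha'\supseteq T_i\mid\alpha\in{\cal A}_i)\ge\frac{r^{|T_i|}}{(m)_{|T_i|}} .
\end{equation}
The empty set satisfies \eqref{maximal}, so such a $T_i$ exists. The $i$-th part consists of the $\alpha\in{\cal A}_i$ with $\alpha'\supseteq T_i$, and ${\cal A}_{i+1}$ is what remains of ${\cal A}_i$. We pass to the part containing $\alpha$, and write $T=T_i$. By maximality, $\alpha'\setminus T$ is $r$-spread on this part.

\smallskip\noindent{\bf (c)} Let $T_0$ consist of the arcs $(u,v)\in T$ with $u\in U^*$ and $v\in V^*$. The other arcs of $T$ lie on no cycle. Delete $T$ from $\alpha'$, its tails from $U$, and its heads from $V$. Also delete the tails of $T_0$ from $U^*$, and its heads from $V^*$. For $v$ in the new $V^*$, redefine $\beta'(v)$ as the first vertex of the new $U^*$ reached from $v$ along the old $\beta'$-arcs and the arcs of $T_0$. The new $\beta'$ is a bijection, and given $T$ it depends only on $\beta$.

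A cycle whose $\alpha'$-arcs all belong to $T_0$ disappears, and we say that it is \emph{destroyed}. Given $T$, whether any cycle is destroyed depends only on $\beta$, so Bob can carry out step (a) in his next move. Every other cycle survives, its length does not increase, and no new cycle appears.

\smallskip
The number of sinks does not increase. Indeed, a new sink must be the tail $u\in U^*$ of an arc $(u,v)\in T\setminus T_0$, and then $v$ is an old sink that has been deleted.

Let $j$ be the number of moves made so far, and let $f$ be the total size of their sets $T$. We stop with \emph{failure} as soon as $f>n/2$. Otherwise we stop with \emph{success} as soon as a move other than the first has $T=\emptyset$. Thus $j\le f+2$ at all times.

Consider a successful subrectangle. The bijection of the last mover is $r$-spread. The other bijection has not changed since its owner's last move, so it is $r$-spread too. Each of $|U|,|V^*|$ is at least $n-f\ge n/2$. Hence $(\alpha',\beta')$ is admissible. No cycle has been destroyed, so ${\cal E}$ holds if and only if $(\alpha',\beta')$ has no cycles. Since $w$ is nondecreasing, $\omega(\alpha,\beta)\ge\omega(\alpha',\beta')$. By Theorem \ref{compare}, the desired inequality holds conditionally on this subrectangle.

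It also holds on every subrectangle that was set aside, because there ${\cal E}$ fails and $\omega\ge0$. So it remains to show that failure has probability $O(e^{-N})$, given ${\cal R}$.

For a random bijection $\sigma$ between $m$-sets, put
\[
\Delta(\sigma)=m!\,\max_x\Pr(\sigma=x)\ge1 .
\]
Initially $\Delta(\alpha')\Delta(\beta')=1/\Pr({\cal R})\le e^{Cn}$. In a move by Alice, let $q_i=\Pr(\alpha\in{\cal A}_i)$. The $i$-th part has probability $p_i=q_i-q_{i+1}$, and $p_i\ge q_ir^{|T_i|}/(m)_{|T_i|}$ by \eqref{maximal}. So passing to this part and deleting $T_i$ multiplies $\Delta(\alpha')$ by at most
\[
\frac1{(m)_{|T_i|}\,p_i}\le\frac1{q_i\,r^{|T_i|}} .
\]
The map from the old $\beta'$ to the new one commutes with permutations of the new domain $V^*$. So all its fibers have the same size, and $\Delta(\beta')$ does not increase. Moreover,
\[
\sum_ip_i\,q_i^{-1/2}\le\int_0^1x^{-1/2}\,dx=2 .
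\]
It follows that
\[
\Psi=2^{-j}\bigl(\Delta(\alpha')\,\Delta(\beta')\,r^f\bigr)^{1/2},
\]
redefined as $0$ on the subrectangles set aside, is a supermartingale. It starts at a value at most $e^{Cn/2}$. At failure,
\[
\Psi\ge\tfrac14(\sqrt r/2)^f\ge\tfrac14e^{(C+2)n/2}.
\]
By Markov's inequality, failure has probability at most $4e^{-n}$. Averaging over the terminal subrectangles completes the proof.
\end{proof}

\section{Number of bits}\label{s:bits}

\begin{Theorem}\label{bits}
$R(\CYC_n)=\Omega(n\ln\ln n)$.
\end{Theorem}

To apply Theorem \ref{rect}, we need to know that the total weight $\E\omega$ is no more than a constant times $\Pr({\cal E})$.

\begin{Lemma}\label{totals}
$\Pr({\cal E})=\eps$ and $\E\omega\le e\tau$.
\end{Lemma}

\begin{proof}
The permutation $\gamma$ is uniform. Build it by inserting the points one at a time, those of $H$ first. The $j$-th point starts a new cycle with probability $1/j$, independently of the past. Hence $\Pr({\cal E})=\prod_{j=h+1}^n(1-1/j)=h/n$.

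Let $a_g$ be the expected product of the weights of all cycles of a uniform permutation of $g$ points, with $a_0=1$. Given the union of the free cycles, $\gamma$ acts on that set as a uniform permutation. So it suffices to prove $a_g\le e\tau$ for all $g\ge1$.

Put $s_g=a_0+\dots+a_g$. The length of the cycle through a given point is uniform on $[g]$, whence
\[
a_g=\frac1g\sum_{\ell=1}^gw(\ell)\,a_{g-\ell}\le\min(\tau,1/g)\,s_{g-1}.
\]
Therefore $s_g\le(1+\tau)^N\le e$ for $g\le N$, and $s_g\le e(g+1)/(N+1)$ for $g\ge N$. Substituting these bounds back gives $a_g\le e\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bits}]
We show first that deciding ${\cal E}$, when Alice holds $\alpha$ and Bob holds $\beta$, takes $\Omega(n\ln\ln n)$ bits. Repeating a protocol a constant number of times reduces its error to $10^{-3}$ on every input. Suppose that the resulting protocol, including the announcement of the answer, uses $b$ bits, where $2^b\le e^{(C-1)n}$.

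For a fixed random string, let ${\cal S}$ be the set of accepted inputs. Recall that $\omega$ vanishes on ${\cal E}$, and note that $\tau\le21\eps$. By Lemma \ref{totals}, the average over the random string of
\[
\tfrac12\Pr({\cal E}\setminus{\cal S})+\E[\omega\,1_{\cal S}]
\]
is at most $10^{-3}(\eps/2+e\tau)\le0.06\,\eps$. Fix a string for which this quantity is at most $0.06\,\eps$.

The set ${\cal S}$ is a disjoint union of at most $2^b$ rectangles, one for each accepting transcript. Those of probability less than $e^{-Cn}$ have total probability at most $e^{-n}$. Applying Theorem \ref{rect} to the others and summing, we get
\[
\E[\omega\,1_{\cal S}]\ge\tfrac12\Pr({\cal E}\cap{\cal S})-O(e^{-N}).
\]
Hence $\eps/2\le0.06\,\eps+O(e^{-N})$. This is impossible, since $\eps\sim1/(20N)$. So $b=\Omega(Cn)$, as claimed.

Next we reduce ${\cal E}$ to $\CYC_{2n}$. Cutting the cycles of $\gamma$ at $H$ produces $h$ paths. Join their starting points to a common center, forming a tree, and thicken the tree and the free cycles into a surface. As in the encoding used in \cite{CP}, its boundary components are the cycles of a product of two permutations.

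Explicitly, take two copies $x^+,x^-$ of every $x\in U_0\cup V_0$, and fix a cyclic permutation $\sigma$ of $H$. Alice defines
\[
\tilde\alpha(u^+)=\alpha(u)^+,\qquad \tilde\alpha(v^-)=\alpha^{-1}(v)^-,
\]
and Bob defines
\[
\tilde\beta(v^+)=\begin{cases}\beta(v)^+,&\beta(v)\notin H,\\ v^-,&\beta(v)\in H,\end{cases}
\qquad
\tilde\beta(u^-)=\begin{cases}\beta^{-1}(u)^-,&u\notin H,\\ \sigma(u)^+,&u\in H.\end{cases}
\]
Then $\tilde\alpha$ is a bijection from $U_0^+\cup V_0^-$ to $V_0^+\cup U_0^-$, and $\tilde\beta$ is a bijection in the opposite direction. Both sets have $2n$ elements.

Start at $u^+$, $u\in H$, and apply $\tilde\alpha$ and $\tilde\beta$ alternately. We follow the path issuing from $u$, turn around just before it reaches $H$ again, return to $u^-$, and pass to $\sigma(u)^+$. Thus the $h$ paths together give one cycle of $\tilde\beta\tilde\alpha$, and each free cycle gives two more. So $\tilde\beta\tilde\alpha$ is a $2n$-cycle if and only if ${\cal E}$ holds.

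This proves the theorem for even sizes. For odd sizes add one point, which Alice fixes and Bob inserts into one of his arcs. The number of cycles of the product does not change.
\end{proof}

\begin{Corollary}\label{graphs}
$R(\CON_n)=\Omega(n\ln\ln n)$. The same bound holds for deciding whether the union of the players' edge sets is a forest. A randomized streaming algorithm that decides either property with error at most $1/3$, making $p$ passes over the edges in arbitrary order, needs $\Omega(p^{-1}n\ln\ln n)$ bits of memory.
\end{Corollary}

\begin{proof}
An instance of $\CYC_M$ is a pair of perfect matchings between two $M$-sets. Subdivide each of Bob's edges, using a new vertex indexed by its tail. We get a simple $2$-regular graph on $3M$ vertices, with the edges split between the players. It is connected if and only if the product is an $M$-cycle. After Alice deletes her edge at a fixed vertex, the same condition is equivalent to the graph being a forest. Take $M=\lfloor n/3\rfloor$, add at most two pendant vertices, and apply Theorem \ref{bits}.

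Finally, the players can simulate $p$ passes of a streaming algorithm by sending its memory to each other $2p-1$ times.
\end{proof}

\end{document}
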